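\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bE}{\mathsf{E}}
\newcommand{\bH}{\mathsf{H}}
\newcommand{\bW}{\mathsf{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\vac}{|\,\rangle}
\newcommand{\tH}{\widetilde{\operatorname{Hilb}}}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{im}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}

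\begin{document}
\title{Exts, Involutions, and Algebraic Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Carlsson--Okounkov formula for the Ext operator may be read as a statement
about the trivial double cover of a surface. We extend it to every surface with
an involution, and prove it in Chow groups with integer coefficients. When the
Ext bundle is orthogonal, the result expresses the square root of its Euler
class through Nakajima operators.
\end{abstract}

\section{Introduction}

\subsection{}

Let $S$ be a nonsingular quasi-projective complex surface, possibly
disconnected, with canonical bundle $\cK$. A line bundle $\cL$ on $S$ defines a
$K$-theory class of rank $k+l$ on $\Hilb_k S\times\Hilb_l S$, with fibers
$$
\bE(\cL)\big|_{(Z_1,Z_2)}=\chi(\cO_{Z_2}\otimes\cL)+\chi(\cO_{Z_1},\cL)
-\chi(\cO_{Z_1},\cO_{Z_2}\otimes\cL)\,.
$$
For proper $S$ this is $\chi(\cL)-\chi(I_{Z_1},I_{Z_2}\otimes\cL)$. Carlsson and
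Okounkov \cite{CO} proved that, in rational equivariant cohomology, the operator
with kernel $\sum_{k,l}c_{k+l}(\bE(\cL))$ is the vertex operator
\begin{equation}\label{CO}
\bW(\cL)=\exp\left(\sum_{m>0}\frac{(-1)^{m-1}}{m}\,\alpha_{-m}(\cL)\right)
\exp\left(-\sum_{m>0}\frac1m\,\alpha_m(\cK-\cL)\right).
\end{equation}
Here $\alpha_{-m}$ are the creation operators of Nakajima \cite{Nak1} and
Grojnowski \cite{Groj}, and $\alpha_m$ are their adjoints. The case $k=0$ is a
formula of Lehn \cite{L}.

In this paper we regard the pair $(Z_1,Z_2)$ as one subscheme of $S\sqcup S$,
and replace $S\sqcup S$ by an arbitrary surface with an involution and a line
bundle. We prove a formula in this generality, which contains \eqref{CO} and
acquires a new term from the fixed curve. It holds modulo rational equivalence
and over $\Z$. The proof is independent of \eqref{CO}, and it offers an answer
to the request, made in \cite{CO}, for a geometric explanation of the vertex
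operator.

Formula \eqref{CO} has been extended before in other directions. For the plane,
it was lifted to $K$-theory in \cite{CNO}, and to cyclic quotients in \cite{AW}.
Negu\c{t} \cite{Ne1,Ne2} used Hecke correspondences to find the commutation
relations of the Ext operator in higher rank. Its relation to virtual classes of
nested Hilbert schemes is studied in \cite{GSY,GT}, and Lehn's operator calculus
is lifted to rational Chow groups in \cite{MN}. The Ext classes in these works
live on a product of two moduli spaces.

\subsection{}\label{s_def}

Let $\sigma$ be an involution of $S$ which is not the identity on any component.
We write $\Gamma\subset S\times S$ for its graph and $C\subset S$ for the
one-dimensional part of its fixed locus. Isolated fixed points are allowed, and
$\cL$ is arbitrary. For $Z\in\Hilb_n=\Hilb_nS$, consider the restriction map
$$
j:\ V_Z=H^0(\cO_Z\otimes\cL)\longrightarrow
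Q_Z=\Hom(I_{\sigma Z},\cO_Z\otimes\cL)\,.
$$
It is an isomorphism over the dense open set
$$
U=\{Z\,|\,Z\cap\sigma Z=\emptyset\}\subset\Hilb_n\,.
$$

Since $\Ext^2(I_{\sigma Z},\cO_Z\otimes\cL)=0$, the complex
$\RHom(I_{\sigma Z},\cO_Z\otimes\cL)$ on $\Hilb_n$ is represented by a map of
vector bundles $Q^0\to Q^1$ with fiberwise kernels $Q_Z$. Let
$$
\rho:\tH_n\to\Hilb_n
$$
be the closure of $\{Q_Z\}_{Z\in U}$ in the Grassmann bundle of $n$-planes in
$Q^0$, and let $\bH$ be its tautological subbundle. These do not depend on the
resolution, because $\tH_n$ lies in the Grassmannian of quotients of the
cokernel of $(Q^1)^*\to(Q^0)^*$. By continuity, $j$ extends to a map
$\rho^*V\to\bH$. Our object of study is the class
$$
\Theta_n=\rho_*\,c_n(\bH)\in A^n(\Hilb_n)
$$
in the Chow group with integer coefficients. This way of taking the Euler class
of a complex is modeled on Chern--Mather classes; compare \cite{HL}.

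\subsection{}

The bundle $\bH$ is one half of the Ext bundle, in the following sense.

\begin{Proposition}\label{p_half}
\textup{(a)} Let $S=S_0\sqcup S_0$, let $\sigma$ exchange the two copies, and
let $\cL=(\cK-\cL_0)\sqcup\cL_0$. Then on $\Hilb_kS_0\times\Hilb_lS_0$ we have
$$
\Theta_{k+l}=(-1)^k\,c_{k+l}(\bE(\cL_0))\,.
$$
\textup{(b)} For general $S$, suppose there is an isomorphism
$\beta:\cL\otimes\sigma^*\cL\to\cK$ with $\sigma^*\beta=-\beta$. Let
$\bE_\sigma$ be the pullback of $\bE(\cL)$ by $Z\mapsto(\sigma Z,Z)$. On an
affine bundle over $\Hilb_n$, the class $\bE_\sigma$ is represented by an
oriented orthogonal vector bundle. After inverting $2$, its square root Euler
class is $\Theta_n$. In particular,
$$
\Theta_n^2=(-1)^n\,c_{2n}(\bE_\sigma)\,.
$$
Both statements also hold equivariantly for a torus preserving the data.
\end{Proposition}

The square root Euler class is that of Edidin and Graham \cite{EG}, see also
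Section 3 of \cite{OT}. It is defined over $\Z[\frac12]$, commutes with
pullbacks, and equals the top Chern class of any positively oriented maximal
isotropic subbundle. Part (b) applies, for example, to every antisymplectic
involution of a symplectic surface, with $\cL=\cO$.

\subsection{}\label{s_thm}

Let $\fA_m\subset\Hilb_k\times S\times\Hilb_{k+m}$ be the closure of the set of
triples $(Z,x,Z\sqcup Z')$ with $Z'$ supported at $x$. It is proper over the
last factor. For cycles $\xi$ on $\Hilb_k$ and $\gamma$ on $S$, one obtains
$\alpha_{-m}(\gamma)\,\xi$ by applying this correspondence to
$\xi\times\gamma$. Applying it twice to $\xi\times\Gamma$ gives
$\alpha_{-m}\alpha_{-m}(\Gamma)\,\xi$. The vacuum $\vac$ is the class of
$\Hilb_0$.

Choose a rational section $s$ of $\cL$ whose divisor $D$ has no component in
$C$. Put $\Sigma=C\cup|D|\cup\sigma|D|$ and
$$
\Lambda_n=\{Z\in\Hilb_n\,|\,\mult_xZ=\mult_{\sigma x}Z
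\textup{ for all }x\notin\Sigma\}\,.
$$
We will see that $\dim\Lambda_n\le n$, so that $A_n(\Lambda_n)$ is simply the
group of $n$-cycles on $\Lambda_n$. When intersections are taken with supports
\cite{F}, the operators $\alpha_{-m}(D)$, $\alpha_{-m}(C)$, and
$\alpha_{-m}\alpha_{-m}(\Gamma)$ act on $\bigoplus_nA_n(\Lambda_n)$. Any
monomial in them, applied to the vacuum, is thus a well-defined cycle.

\begin{Theorem}\label{t_main}
For all $S$, $\sigma$, $\cL$, and $D$ as above,
\begin{multline}\label{main}
\sum_{n\ge0}\Theta_n=\exp\Bigg(\sum_{m>0}\frac{(-1)^{m-1}}{m}\,\alpha_{-m}(D)
+\sum_{m>0\textup{ odd}}\frac1m\,\alpha_{-m}(C)\\
-\sum_{m>0}\frac1{2m}\,\alpha_{-m}\alpha_{-m}(\Gamma)\Bigg)\vac\,.
\end{multline}
The cycles on the right have integer coefficients, and the equality holds in the
integral Chow groups. If a torus $T$ acts on $S$ and $\cL$ and commutes with
$\sigma$, then \eqref{main} holds in rational $T$-equivariant Chow groups and
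cohomology, with $c_1(\cL)$ in place of $D$.
\end{Theorem}

For the trivial double cover we obtain the following statement.

\begin{Corollary}\label{c_CO}
Let $S=S_0\sqcup S_0$ with $\sigma$ exchanging the copies, and let
$\cL=\cL_1\sqcup\cL_2$. The classes $(-1)^k\Theta_{k+l}$ on
$\Hilb_kS_0\times\Hilb_lS_0$ form the correspondence
$$
\exp\left(\sum_{m>0}\frac{(-1)^{m-1}}{m}\,\alpha_{-m}(\cL_2)\right)
\exp\left(-\sum_{m>0}\frac1m\,\alpha_m(\cL_1)\right).
$$
\end{Corollary}

\noindent
Here the two line bundles are independent. By Proposition \ref{p_half}(a), the
case $\cL_1=\cK-\cL_2$ is \eqref{CO}, lifted to Chow groups. The corollary is
deduced in Section \ref{s_cycle}, where we also write out the integral cycle.

\subsection{}

The reason for the shape of \eqref{main} is a dimension count. The class
$\Theta_n$ localizes canonically to $\Lambda_n$, where it becomes a cycle. The
multiplicities of this cycle factor over clusters of points, which produces an
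exponential. A cluster can contribute only if it moves with as many parameters
as its length. This leaves a point moving on a curve and a pair $\{x,\sigma x\}$
moving on $S$, which give the linear and the quadratic terms.

For the plane, Theorem \ref{t_main} is a Littlewood-type identity for Jack
polynomials. Theorem \ref{t_mac} below is its $K$-theoretic analog, and is
equivalent to an identity conjectured by Letellier and Rodriguez-Villegas
\cite{LRV}. We do not prove a $K$-theoretic formula for other surfaces.

\section{Applications}

\subsection{An explicit cycle}\label{s_cycle}

\subsubsection{}

Write $D+C=\sum r_iD_i$, where the $D_i$ are distinct irreducible curves. Given
$d\ge0$ and partitions $\mu=(\mu^i)$, consider the subschemes consisting of $d$
reduced free orbits of $\sigma$ and, for each $i$, of punctual subschemes of
lengths $\mu^i_1,\mu^i_2,\dots$ at points of $D_i$. All the points are to be
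distinct. Let $\Lambda(d,\mu)$ be the closure of this locus.

\begin{Corollary}\label{c_cycle}
In the integral Chow groups,
$$
\sum_n\Theta_n=\sum_{d,\mu}(-1)^d\prod_{i,k}\binom{r_i}{\mu^i_k}\,
[\Lambda(d,\mu)]\,.
$$
\end{Corollary}

\noindent
In particular, this gives an integral cycle representing $c_{k+l}(\bE(\cL_0))$
for any line bundle $\cL_0$, effective or not. For $D=0$, the right side is the
$n$-dimensional part of the fixed locus $(\Hilb_n)^\sigma$, taken with signs and
summed over $n$. Theorem \ref{t_main} then computes its class in the Nakajima
basis.

\begin{proof}
We use the proof of Theorem \ref{t_main}. By Section \ref{s_local}, it is enough
to find the multiplicity of the cycle \eqref{main} along a single cluster of
each of the kinds (i)--(iii) of Lemma \ref{l_dim}.

For a smooth curve $D_1$, the operator $\alpha_{-m}(D_1)$ acts on the cycles
$\Lambda(0,\mu^1)$ as the power sum $p_m$ acts on monomial symmetric functions,
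see \cite{Groj} and Section 9.3 of \cite{Nak2}. Since
$$
\exp\Big(r\sum_m(-1)^{m-1}p_m/m\Big)=\prod_i(1+x_i)^r\,,
$$
a cluster of kind (ii) and length $m$ has multiplicity $\binom rm$.

For the other two kinds take $\cL=\cO$ and $s=1$. Let $\Phi_n$ be the sum of the
$n$-dimensional components of $(\Hilb_n)^\sigma\subset\Lambda_n$, each weighted
by the determinant of $\sigma$ on $H^0(\cO_Z)$. These cycles are local and
multiplicative in the sense of Section \ref{s_local}. Consider the plane of
Section \ref{s_plane}, with $t_1+t_2=0$. Exactly one of the two tangent weights
\eqref{tangent} of each square is normal to the fixed locus, and it equals
$(-1)^l(a+l+1)t_2$. The determinant of $\sigma$ is $\prod_\square(-1)^l$. Hence
$\Phi_n$ has the restrictions \eqref{fixed} at the fixed points.

The induction of Section \ref{s_end} now shows that $\Phi_n$ is the cycle
\eqref{main}. A general cluster of kind (i) or (iii) is $\sigma$-invariant only
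if $m=1$, and then its weight is $-1$ or $1$, respectively.
\end{proof}

\subsubsection{}

We now deduce Corollary \ref{c_CO}. In that case $C$ is empty. By Corollary
\ref{c_cycle} with $D=0$, the quadratic term of \eqref{main} creates
$\sum_k(-1)^k[\Delta_k]$ from the vacuum, where $\Delta_k$ is the diagonal of
$\Hilb_kS_0$. The sign $(-1)^k$ turns this into the identity correspondence, and
multiplies $\alpha_{-m}(\cL_1)$ by $(-1)^m$. It remains to note that applying
$\alpha_{-m}$ to the first factor of a correspondence is the same as composing
it on the right with $\alpha_m$.

\subsection{Littlewood-type formulas}

We follow the notation of \cite{Mac}. In particular, $a=a(\square)$ and
$l=l(\square)$ are the arm and the leg of a square. Let $P^{(\theta)}_\lambda$
be the monic Jack polynomial with parameter $\theta=1/\alpha$. We show in
Section \ref{s_plane} that Theorem \ref{t_main}, for a reflection of $\C^2$ and
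$\cL=\cK^{1/2}$, takes the following form.

\begin{Corollary}\label{c_jack}
\begin{equation}\label{jack}
\sum_\lambda P^{(\theta)}_\lambda(x)\prod_{\square\in\lambda}
\frac{a+\frac12+\theta(l+\frac12)}{a+1+\theta l}
=\prod_i(1-x_i)^{-\frac{1+\theta}2}\prod_{i<j}(1-x_ix_j)^{-\theta}\,.
\end{equation}
\end{Corollary}

The same identity holds for the Macdonald polynomials $P_\lambda$, with each
factor replaced by its $q$-analog.

\begin{Theorem}\label{t_mac}
\begin{equation}\label{mac}
\sum_\lambda P_\lambda(x;q,t)\prod_{\square\in\lambda}
\frac{1-q^{a+\frac12}t^{l+\frac12}}{1-q^{a+1}t^{l}}
=\prod_i\frac{(\sqrt{qt}\,x_i;q)_\infty}{(x_i;q)_\infty}
\prod_{i<j}\frac{(tx_ix_j;q)_\infty}{(x_ix_j;q)_\infty}\,.
\end{equation}
\end{Theorem}

Put $q^{1/2}=z$ and $t^{1/2}=1/w$, replace $x_i$ by $-x_i/w$, and use the
relation
$\tilde H_\lambda[X(1-t);q,t^{-1}]=t^{-n(\lambda)}J_\lambda[X;q,t]$.
Then \eqref{mac} becomes
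\begin{multline*}
\sum_\lambda\tilde H_\lambda(x;z^2,w^2)\prod_{\square\in\lambda}
\frac{z^{2a+1}-w^{2l+1}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\\
=\Exp\left(\frac{(z-w)\,m_1+m_{11}+m_2/(1+z^2)}{(z^2-1)(1-w^2)}\right),
\end{multline*}
where $\Exp$ is the plethystic exponential. This identity was conjectured in
\cite{LRV} in connection with character stacks of the punctured real projective
plane. We are not aware of an earlier proof.

\subsection{Proof of Theorem \ref{t_mac}}

\subsubsection{}

Set $\gamma=\sqrt{qt}$, $\kappa=\gamma/t=q/\gamma$, and
$\partial_m=\partial/\partial p_m$. A square $(i,j)$ has weight
$\chi=q^{j-1}t^{1-i}$. We use the operator
$$
\eta(z)=\sum_k\eta_kz^{-k}=
\exp\left(\sum_{m>0}\frac{1-t^{-m}}m\,p_mz^m\right)
\exp\left(-\sum_{m>0}(1-q^m)z^{-m}\partial_m\right).
$$
Its constant term is the Macdonald operator \cite{AMOS,GHT}:
$$
\eta_0P_\lambda=\varepsilon_\lambda P_\lambda\,,\qquad
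\varepsilon_\lambda=1-(1-q)(1-t^{-1})\sum_{\square\in\lambda}\chi_\square\,.
$$
We will show that both sides of \eqref{mac} solve the equations
\begin{align}
\big((1-q)\partial_1-(1-t)p_1\big)F&=(1-\gamma)\,F\,,\label{E1}\\
\big(\gamma\,\eta_{-1}-\eta_1\big)F&=(1-\gamma)\,\eta_0F\,.\label{E2}
\end{align}

A solution is determined by its constant term. Indeed, the lowest homogeneous
component of any solution is killed by $\partial_1$ and $\eta_1$. Setting $q=1$
and then $t=1$ in $\big(\eta_1/(q-1)-\partial_1\big)/(1-t^{-1})$ gives
$\sum_{m>0}\frac{m+1}{m}p_m\partial_{m+1}$. Iterated commutators of this
operator with $\partial_1$ give all the $\partial_m$. So the joint kernel
vanishes in positive degrees after specialization, and hence for generic $q,t$.

\subsubsection{}

The right side of \eqref{mac} is
$$
\Omega=\exp\sum_{m>0}\frac1m\left(\frac{1-\gamma^m}{1-q^m}\,p_m
+\frac{1-t^m}{1-q^m}\,\frac{p_m^2-p_{2m}}2\right),
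$$
which clearly satisfies \eqref{E1}. Shifting $p_m$ by $-(1-q^m)z^{-m}$, we find
$$
\frac{(z-\gamma)(z+1)}{z}\,\eta(z)\,\Omega=\left(z-\frac tz\right)
\exp\left(\sum_{m>0}\frac{1-t^{-m}}m\,p_m\big(z^m+(t/z)^m\big)\right)\Omega\,.
$$
The right side changes sign under $z\mapsto t/z$. Its constant term in $z$
therefore vanishes, and this is \eqref{E2}.

\subsubsection{}

Write the left side of \eqref{mac} as $\sum c_\lambda P_\lambda$. We treat it by
a residue computation of the kind used for the Ext operator in \cite{Ne1}. Let
$$
Y_\lambda(u)=(u-1)\prod_{\square\in\lambda}
\frac{(u-q\chi_\square)(u-\chi_\square/t)}
{(u-\chi_\square)(u-\kappa^2\chi_\square)}
=\frac{\prod_{\textup{addable}}(u-\chi)}
{\prod_{\textup{removable}}(u-\kappa^2\chi)}\,,
$$
and
$$
\omega_\lambda=\frac{1-\gamma}{\kappa-1}\,
\frac{Y_\lambda(\kappa u)}{Y_\lambda(u)}\,\frac{du}u\,.
$$
The poles of $\omega_\lambda$ in $\C^*$ are simple. They lie at $u=\chi$ for
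addable squares and at $u=\kappa\chi$ for removable ones. Since
$Y_\lambda(0)\ne0$ and $Y_\lambda=u-\varepsilon_\lambda+O(u^{-1})$ at infinity,
the sums over these poles are
\begin{equation}\label{ressum}
\sum\operatorname{Res}\omega_\lambda=1-\gamma\,,\qquad
\sum\operatorname{Res}u\,\omega_\lambda=(1-\gamma)\,\varepsilon_\lambda\,.
\end{equation}

Let $\mu$ be obtained from $\lambda$ by adding a square of weight $\chi$. The
products below run over the squares of $\lambda$ in its column or its row, and
$h=q^at^l$ is computed in $\lambda$. The Pieri rule, \cite{Mac} VI.6.24, gives
\begin{align*}
[P_\mu]\,p_1P_\lambda&=\prod_{\textup{col}}\frac{(1-qh)(1-t^2h)}{(1-th)(1-qth)}\,,\\
[P_\lambda]\,\partial_1P_\mu&=\prod_{\textup{row}}\frac{(1-th)(1-q^2h)}{(1-qh)(1-qth)}\,,
\end{align*}
while by definition
$$
\frac{c_\mu}{c_\lambda}=\frac{1-\gamma}{1-q}
\prod_{\textup{col}}\frac{(1-\gamma th)(1-qh)}{(1-\gamma h)(1-qth)}
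\prod_{\textup{row}}\frac{(1-\gamma qh)(1-qh)}{(1-\gamma h)(1-q^2h)}\,.
$$
The product
$$
\Pi(v)=\prod_{\textup{col}}\frac{v-qth}{v-qh}
\prod_{\textup{row}}\frac{v-(qth)^{-1}}{v-(th)^{-1}}
$$
telescopes, and yields
$$
Y_\lambda(v\chi)=\chi\,(v-1)\,\Pi(v)\,,\qquad
Y_\mu(v\chi)=\chi\,\frac{(v-q)(v-1/t)}{v-\kappa^2}\,\Pi(v)\,.
$$
Comparing these formulas factor by factor, we obtain
\begin{align*}
\frac{c_\mu}{c_\lambda}\,[P_\lambda]\,(1-q)\partial_1P_\mu
&=(1-\gamma)\,\frac{\Pi(\kappa)}{\Pi(1)}
=\operatorname*{Res}_{u=\chi}\omega_\lambda\,,\\
\frac{c_\lambda}{c_\mu}\,[P_\mu]\,(1-t)p_1P_\lambda
&=\frac{(1-q)(1-t)}{1-\gamma}\,\frac{\Pi(\kappa^2)}{\Pi(\kappa)}
=-\operatorname*{Res}_{u=\kappa\chi}\omega_\mu\,.
\end{align*}
Thus \eqref{E1} is the first equality in \eqref{ressum}. Next,
$$
[\partial_1,\eta_0]=(1-t^{-1})\,\eta_1\,,\qquad
[\eta_0,p_1]=-(1-q)\,\eta_{-1}\,.
$$
So the matrix elements of $-\eta_1$ and $\gamma\eta_{-1}$ are those of
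$(1-q)\partial_1$ and $-(1-t)p_1$, multiplied by $\chi$ and $\kappa\chi$
respectively. Hence \eqref{E2} is the second equality in \eqref{ressum}, and
Theorem \ref{t_mac} follows.

\section{Proof of Theorem \ref{t_main}}

\subsection{}

We begin with Proposition \ref{p_half}. By Jouanolou's trick, a quasi-projective
variety has a torsor under a vector bundle whose total space is affine.
Pullback to it is an isomorphism on Chow groups and commutes with the
construction of Section \ref{s_def}. This device was applied to the Ext class in
\cite{GT}. The self-dual resolutions below are of the type used in \cite{OT}.

Let $Z_1,Z_2$ be two flat families of finite subschemes of $S$ over an affine
base, and put
$$
R=\RHom(\cO_{Z_1},\cO_{Z_2}\otimes\cL)\,,
$$
$$
V_1=H^0(\cO_{Z_1}\otimes\cK\otimes\cL^{-1})\,,\qquad V_2=H^0(\cO_{Z_2}\otimes\cL)\,.
$$
The map $\cO\to\cO_{Z_1}$ induces $i:R\to V_2$. The analogous map for the Serre
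dual complex gives $i':V_1^*[-2]\to R$.

\begin{Lemma}\label{l_res}
The complex $R$ is represented by vector bundles
$$
V_2\xrightarrow{\ j\ }E\xrightarrow{\ j'\ }V_1^*
$$
in such a way that $i$ is the projection to the first term and $i'$ is the
inclusion of the last. Suppose $Z_1=\sigma Z_2$ and $\beta$ is as in Proposition
\textup{\ref{p_half}(b)}, so that $V_1\cong V_2$. Then $E$ has a nondegenerate
symmetric form for which $j'=j^*$.
\end{Lemma}

\begin{proof}
Over an affine base, morphisms in the derived category between bounded complexes
of vector bundles are homotopy classes of chain maps. Write
$R=[R^0\to R^1\to R^2]$. At every point, $i$ is injective on
$\Hom(\cO_{Z_1},\cO_{Z_2}\otimes\cL)$. Thus $R^0$ is a subbundle of
$V_2\oplus R^1$, and we may replace the first two terms by
$V_2\to(V_2\oplus R^1)/R^0$. Dually, $i'$ surjects onto $\Ext^2$, and we pull the
last two terms back along $V_1^*\to R^2$. This proves the first claim.

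In the second situation, Serre duality gives the perfect pairing
$$
(f,g)=\int_S\beta\,\tr(f\circ\sigma^*g)
$$
on $R$. The trace is graded symmetric, the integral is $\sigma$-invariant, and
$\beta$ is odd. Hence $(g,f)=-(-1)^{|f||g|}(f,g)$, so the pairing is a symmetric
form on $R[1]$. With the appropriate sign in $V_1\cong V_2$, it makes $i'$ the
transpose of $i$.

Represent the form by a chain map $\phi=(\phi^0,\phi^1,\phi^2)$ from
$V_2\to E\to V_2^*$ to the dual complex $V_2\to E^*\to V_2^*$. Compatibility
with $i$ and $i'$ means that $\phi^0=1+hj$ and $\phi^2=1+j^*h'$ for some $h,h'$.
Changing $\phi$ by this homotopy, we may assume $\ph^0=\phi^2=1$. The transpose
of $\phi$ is homotopic to $\phi$, so after averaging the two, $\phi^1$ is
symmetric. It is invertible because $\phi$ is a quasi-isomorphism. Finally,
$j'=j^*$ because $\phi$ is a chain map.
\end{proof}

The class of $E$ is $V_2+V_1^*-R=\bE(\cL)$. Taking the cones of $i$ and of its
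Serre dual analog, we find
\begin{align*}
\RHom(I_{Z_1},\cO_{Z_2}\otimes\cL)&=[E\xrightarrow{\ j'\ }V_1^*]\,,\\
\RHom(I_{Z_2},\cO_{Z_1}\otimes\cK\otimes\cL^{-1})&=[E^*\xrightarrow{\ j^*\ }V_2^*]\,.
\end{align*}
Where $Z_1$ and $Z_2$ are disjoint, $R$ is acyclic, so $\ker j'=\im j$.

In case (a), apply this to $S_0$ and $\cL_0$. We get $\bH=\bH_2\oplus\bH_1$,
where $\bH_2\subset\rho^*E$ is the limit of $\im j$, and
$\bH_1\subset\rho^*E^*$ is the limit of its annihilator. Thus
$\bH_1=(\rho^*E/\bH_2)^*$ has rank $k$, and
$c_{k+l}(\bH)=(-1)^k\rho^*c_{k+l}(E)$. Since $\rho$ is birational, (a) follows.

In case (b), $\im j$ is maximal isotropic over $U$, and we declare it positive.
This is a section over $U$ of the \'etale double cover of orientations, and it
extends because the base is normal. The limit $\bH\subset\rho^*E$ is then a
positive maximal isotropic subbundle, which proves (b). For the equivariant
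statements, run the same argument on the Borel construction of Section
\ref{s_equiv}.

\subsection{}

We turn to the sets $\Lambda_n$. They are closed, being the preimages of finite
unions of images of finite maps to the symmetric power of $S$.

\begin{Lemma}\label{l_dim}
We have $\dim\Lambda_n\le n$. A general point of an $n$-dimensional component is
a union of clusters, supported in distinct orbits of $\sigma$, of the following
kinds:
\begin{enumerate}
\item[\textup{(i)}] two punctual subschemes of the same length $m$, at points
$x\ne\sigma x$ outside $\Sigma$;
\item[\textup{(ii)}] a punctual subscheme of length $m$ at a general point of a
component of $\Sigma$ not contained in $C$;
\item[\textup{(iii)}] a punctual subscheme of length $m$ at a general point of a
component of $C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Brian\c{c}on's theorem \cite{Br}, the subschemes of length $m$ at a given
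point form an irreducible variety of dimension $m-1$. Stratify $\Lambda_n$ by
multiplicities. A pair of kind (i) moves with $2+2(m-1)=2m$ parameters, and a
punctual subscheme on $\Sigma$ with $m$ parameters. The only other possibility
is a subscheme at an isolated fixed point, which has $m-1$ parameters. Any
condition on the position of the points of $\Sigma$ lowers the dimension.
\end{proof}

\subsection{}\label{s_adm}

The bundle $\bH$ need not have any algebraic sections. We will nevertheless
construct a nonvanishing continuous section away from $\Lambda_n$, unique up to
homotopy.

For a function $f$ defined near $Z$, put $\tr_Zf=\sum_x\mult_x(Z)f(x)$. Call
$v\in V_Z$ \emph{admissible} if $v=fs|_Z$, where $f$ is holomorphic on a
$\sigma$-invariant neighborhood of $Z$, the section $fs$ is holomorphic at the
points of $Z$, and
$$
\sigma^*f=-f\,,\qquad f|_\Sigma=0\,,\qquad\tr_Zf=1\,.
$$
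The admissible vectors form a convex subset of $V_Z$.

\begin{Lemma}\label{l_adm}
If $v\in V_Z$ is admissible, then $Z\notin\Lambda_n$ and $j(v)\ne0$. Near every
$Z\notin\Lambda_n$ there is a continuous section of $V$ with admissible values.
\end{Lemma}

\begin{proof}
Since $f$ is odd,
$$
\sum_x(\mult_xZ-\mult_{\sigma x}Z)\,f(x)=2\,.
$$
So some $x$ has $f(x)\ne0$ and $\mult_xZ\ne\mult_{\sigma x}Z$. It lies outside
$\Sigma$, whence $Z\notin\Lambda_n$. Replacing $x$ by $\sigma x$ if necessary,
we may assume $\mult_xZ>\mult_x\sigma Z$. The vector $v$ generates
$\cO_Z\otimes\cL$ at $x$. If $j(v)$ vanished, we would have
$I_{\sigma Z}\subset I_Z$ at $x$, contradicting this inequality.

Conversely, suppose $x\notin\Sigma$ and $d=\mult_xZ-\mult_{\sigma x}Z\ne0$. Take
$f=1/d$ near $x$, $f=-1/d$ near $\sigma x$, and $f=0$ near the other orbits
meeting $Z$. This one function serves for all subschemes close to $Z$.
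\end{proof}

A partition of unity gives an admissible section $v$ on
$\Hilb_n\setminus\Lambda_n$, and any two are homotopic by convexity. The section
$j(v)$ thus defines a relative Euler class
$$
e(\bH,jv)\in H^{2n}\big(\tH_n,\ \tH_n\setminus\rho^{-1}\Lambda_n;\ \Z\big)
$$
that does not depend on $v$. We set
$$
\Theta^s_n=\rho_*\big(e(\bH,jv)\cap[\tH_n]\big)\in H^{BM}_{2n}(\Lambda_n,\Z)\,.
$$
By Lemma \ref{l_dim}, this is an algebraic $n$-cycle with integer coefficients.

\subsection{}\label{s_chow}

The cycle $\Theta^s_n$ is clearly homologous to $\Theta_n$. To prove more, we
treat $\tr_Z$ as a cosection, following an idea of Kiem and Li \cite{KL}.

\begin{Lemma}\label{l_chow}
The class of $\Theta_n^s$ in $A^n(\Hilb_n)$ is $\Theta_n$.
\end{Lemma}

\begin{proof}
Let $n>0$. Choose a $\sigma$-invariant effective divisor $D'$ with support
$\Sigma$ such that $D+D'\ge0$. Let $\mathfrak Y\subset\Hilb_n\times S$ be the
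union of the universal subscheme and its image under $\sigma$. Choose a vector
bundle $\pi:N\to\Hilb_n$ that surjects onto the odd part of the direct image of
$\cO_{\mathfrak Y}\otimes\cO(-D')$.

A point of $N$ over $Z$ is represented by an odd section $f$ of $\cO(-D')$ near
$Z\cup\sigma Z$, and all such $f$ occur. The formulas $u(f)=fs|_Z$ and
$\tau(f)=\tr_Zf$ define algebraic bundle maps
$$
u:N\to V\,,\qquad\tau:N\to\cO\,.
$$
Where $\tau\ne0$, the vector $u/\tau$ is admissible. By Lemma \ref{l_adm} and
its proof, $\tau$ is surjective exactly over the complement of $\Lambda_n$.

Let $N_0=\{\tau=0\}\subset N$. On the total space of $\rho^*N$, the section $ju$
of $\bH$ vanishes only over $N_0$. Its localized top Chern class, see Section
14.1 of \cite{F}, pushes forward to a class $\xi\in A_*(N_0)$ whose image in
$A^n(N)$ is $\pi^*\Theta_n$.

Over the complement of $\Lambda_n$, the divisor $N_0$ is a vector bundle. There
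$\xi$ is pulled back from the restriction of some $\psi\in A^{n-1}(\Hilb_n)$. By
the excision sequence,
\begin{equation}\label{xi}
\xi=\dv(\tau)\cdot\pi^*\psi+\pi^*\zeta\quad\textup{in }A_*(N_0)
\end{equation}
for some $n$-cycle $\zeta$ on $\Lambda_n$. The first term vanishes in $A^n(N)$,
so $\zeta$ represents $\Theta_n$.

It remains to identify $\zeta$. Map \eqref{xi} to $H^{2n}(N,N\setminus N_0)$,
where the localized Chern class becomes the relative Euler class, see Section
19.2 of \cite{F}. Let $\nu$ be the continuous section of $N$ dual to $\tau$ in a
Hermitian metric. Then $\tau\nu\ge0$, with equality exactly on $\Lambda_n$. Pull
\eqref{xi} back by $\nu$ to
$$
H^{2n}(\Hilb_n,\Hilb_n\setminus\Lambda_n)=H^{BM}_{2n}(\Lambda_n)\,.
$$
This operation is the cap product with a Thom class, so it commutes with
$\rho_*$. Since $u\nu$ is a positive multiple of an admissible section off
$\Lambda_n$, the left side becomes $\Theta^s_n$. The class of $\dv(\tau)$ comes
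from $H^2(\C,\C^*)$. It pulls back to zero, because $\tau\nu$ factors through
the pair $([0,\infty),(0,\infty))$. The last term becomes $\zeta$. Hence
$\zeta=\Theta^s_n$.
\end{proof}

\subsection{}\label{s_local}

Let $\Xi_n$ be the rational $n$-cycle on $\Lambda_n$ defined by the right side
of \eqref{main}. We will prove the equality of cycles
\begin{equation}\label{cycles}
\Theta^s_n=\Xi_n\,.
\end{equation}
By Lemma \ref{l_chow}, this implies the nonequivariant part of the theorem,
including integrality.

Both sides of \eqref{cycles} are \emph{local}. That is, for a $\sigma$-invariant
analytic open set $S'\subset S$, their restrictions to $\Hilb_nS'$ depend only
on $(S',\sigma,\cL,s)$ up to biholomorphism. For $\Theta_n^s$, this holds
because $\tH_n$, $\bH$, $j$, and admissibility have this property. The cycle
$\Xi_n$ may be computed in Borel--Moore homology with supports, and the part of
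$\fA_m$ lying over $\Hilb_{k+m}S'$ is the correspondence $\fA_m$ of $S'$.

\begin{Lemma}\label{l_mult}
Both sides of \eqref{cycles} are multiplicative. That is, if $S_1,S_2$ are
disjoint invariant open sets, then the restriction of each side to
$\Hilb_{n_1}S_1\times\Hilb_{n_2}S_2$ is the product of the corresponding cycles
for $S_1$ and $S_2$.
\end{Lemma}

\begin{proof}
The exponent in \eqref{main} is a sum of two operators acting on different
factors. This gives the claim for $\Xi$.

The varieties $\tH_n$ and $\Lambda_n$ are products, and $V$, $\bH$, $j$ are
direct sums. Let $v_1,v_2$ be admissible sections for $S_1,S_2$. Choose
continuous functions $\varphi_i\ge0$, vanishing exactly on $\Lambda_{n_i}$, such
that $\varphi_iv_i$ extends continuously by zero. Off
$\Lambda_{n_1}\times\Lambda_{n_2}$, the section
$$
(\varphi_1v_1,\varphi_2v_2)/(\varphi_1+\varphi_2)
$$
is admissible. So the relative Euler class of $\bH$ is that of the direct sum of
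the sections $j(\varphi_iv_i)$. This is the product of the two relative Euler
classes.
\end{proof}

Each kind of cluster in Lemma \ref{l_dim} has a standard neighborhood. For kinds
(i) and (iii), the section $s$ trivializes $\cL$, and $\sigma$ is either the
exchange of two bidisks or the reflection $(x_1,x_2)\mapsto(x_1,-x_2)$.

For kind (ii), at a point $x$, the nearby subschemes avoid a neighborhood of
$\sigma x$. Then $\bH=V$, and only the operators $\alpha_{-m}(D)$ contribute to
$\Xi$. Both cycles depend only on the data near $x$, where we may take
$\Sigma=\{x_2=0\}$ and $s=x_2^r$ with $r\in\Z$.

Therefore, along a component of $\Lambda_n$ formed by single clusters, the
multiplicity of each side of \eqref{cycles} depends only on $n$, on the kind of
the cluster, and, for kind (ii), on $r$.

\subsection{}\label{s_equiv}

Now let a torus $T$ act. Equivariant Chow groups and cohomology in a given
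degree are those of the Borel construction over a product $B$ of large
projective spaces. Let $S_B\to B$ be the associated family of surfaces. Its
total space is quasi-projective.

Take a rational section of $\cL_B$ whose divisor contains no component of $C_B$
and no component of any fiber. The ratio of general sections of two sufficiently
ample line bundles will do, since vanishing on a component of a fiber then
imposes more than $\dim B$ conditions. The constructions of Sections
\ref{s_thm}, \ref{s_adm}, and \ref{s_chow} apply without change to the relative
Hilbert scheme. They give two cycles of dimension $n+\dim B$ on the relative
$\Lambda_n$, which represent the two sides of \eqref{main}.

The fibers of $\Lambda_n\to B$ have dimension at most $n$. So all components of
these cycles dominate $B$, and the cycles are determined by their restrictions
to a general fiber. Since $\tH_n$ and $\fA_m$ are locally trivial over $B$, the
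restrictions are the cycles $\Theta^s_n$ and $\Xi_n$ of that fiber.

This has two consequences. First, \eqref{cycles} implies the equivariant part of
the theorem. Second, if $s$ is a $T$-invariant section on $S$ itself, then the
invariant cycles $\Theta^s_n$ and $\Xi_n$ represent the two sides of
\eqref{main} equivariantly.

\subsection{}\label{s_plane}

Consider $S=\C^2$ with $\sigma(x_1,x_2)=(x_1,-x_2)$. Let $T$ be a double cover
of the diagonal torus, with tangent weights $t_1,t_2$, and let $\cL$ be the
trivial bundle of weight $-(t_1+t_2)/2$. Proposition \ref{p_half}(b) applies
with $\beta=dx_1\wedge dx_2$.

The fixed points of $\Hilb_n$ are the ideals
$I_\lambda=(x_1^{\lambda_i}x_2^{i-1})$. The tangent weights at $I_\lambda$ are
\begin{equation}\label{tangent}
(a+1)t_1-lt_2\,,\qquad -at_1+(l+1)t_2\,,\qquad\square\in\lambda\,.
\end{equation}

\begin{Lemma}\label{l_fixed}
\begin{equation}\label{fixed}
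\Theta_n\big|_{I_\lambda}=\prod_{\square\in\lambda}
\big((l+\tfrac12)\,t_2-(a+\tfrac12)\,t_1\big)\,.
\end{equation}
\end{Lemma}

\begin{proof}
Since $\sigma$ fixes $I_\lambda$, the fiber of $\bE_\sigma$ there is the tangent
space twisted by $\cL$. Its weights are the factors in \eqref{fixed} and their
negatives. Proposition \ref{p_half}(b) thus gives \eqref{fixed} up to sign.

To find the sign, restrict to the subtorus $t_2=0$. Choose distinct positive
numbers $y_i$. The subschemes
$$
Z_\epsilon=\bigsqcup_i\{x_1^{\lambda_i}=0,\ x_2=\epsilon y_i\}\,,\qquad\epsilon\ne0\,,
$$
are fixed by this subtorus and tend to $I_\lambda$ as $\epsilon\to0$. They lie
in $U$, where $\Theta_n=c_n(V)$. Hence at $t_2=0$ the restriction equals
$$
\prod_i\prod_{a=0}^{\lambda_i-1}\big(-(a+\tfrac12)\,t_1\big)\,,
$$
which is nonzero and agrees with \eqref{fixed}.
\end{proof}

Identify the equivariant cohomology with symmetric functions by
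$\alpha_{-m}(1)\mapsto p_m$. The class of $I_\lambda$ then becomes
$t_2^{|\lambda|}J_\lambda|_{p_m\mapsto t_1p_m}$, where $J_\lambda$ is the
integral Jack polynomial with $\theta=-t_2/t_1$, see \cite{LQW,Vass}. Moreover,
$[C]=t_2$ and $[\Gamma]=t_1t_2$.

Apply localization, using \eqref{tangent} and \eqref{fixed}, and replace
$t_1p_m$ by $(-1)^mp_m$. The left side of \eqref{main} becomes the left side of
\eqref{jack}. The right side becomes
$$
\exp\left(\theta\sum_{m>0}\frac{p_m^2}{2m}
+\frac{1+\theta}2\sum_{m\textup{ odd}}\frac{p_m}m
+\frac{1-\theta}2\sum_{m\textup{ even}}\frac{p_m}m\right),
$$
which is the right side of \eqref{jack}. This proves that Corollary \ref{c_jack}
follows from the theorem.

On the subtorus $t_1+t_2=0$ we have $\theta=1$, and \eqref{jack} is the
classical identity
$$
\sum_\lambda s_\lambda=\prod_i(1-x_i)^{-1}\prod_{i<j}(1-x_ix_j)^{-1}\,,
$$
see \cite{Mac}, I.5, Example 4. This subtorus fixes the section $s=1$. By
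Section \ref{s_equiv}, the cycles $\Theta^s_n$ and $\Xi_n$ of the plane
therefore have the same class in its equivariant cohomology.

\subsection{}\label{s_end}

We now prove \eqref{cycles} by induction on $n$, for all $(S,\sigma,\cL,s)$ at
once. The case $n=0$ is trivial. By Lemma \ref{l_mult} and the inductive
hypothesis, the two sides have equal multiplicities along every component of
$\Lambda_n$ whose general point has at least two clusters. By Section
\ref{s_local}, each of the remaining multiplicities may be compared in any one
example where it occurs.

For kind (ii), take $S=\bP^2\sqcup\bP^2$ and $D=r\ell\sqcup\ell$, where $\ell$
is a line, and consider the subschemes of the first copy. There
$\Theta_n=c_n(V)$, and \eqref{main} holds in cohomology by the top degree part
of Lehn's formula
$$
\sum_nc(V)=\exp\left(\sum_{m>0}\frac{(-1)^{m-1}}m\,\alpha_{-m}(c(\cL))\right)\vac\,,
$$
which is Theorem 4.6 in \cite{L}. The difference $\Theta^s_n-\Xi_n$ is a
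multiple of the cycle $\alpha_{-n}(\ell)\vac$, whose cohomology class is
nonzero. So the difference vanishes.

For kinds (i) and (iii), take the plane of Section \ref{s_plane} with
$t_1+t_2=0$ and $s=1$. If $n$ is odd, the difference is a multiple of one
component, whose equivariant class is $\alpha_{-n}(C)\vac=t_2p_n\ne0$. If
$n=2m$, it is a combination of two components. These two support the cycles
$$
\alpha_{-n}(C)\vac\,,\qquad\alpha_{-m}\alpha_{-m}(\Gamma)\vac\,,
$$
whose classes $t_2p_n$ and $t_1t_2\,p_m^2$ are linearly independent. Hence the
classes of the two components are linearly independent as well. By Section
\ref{s_plane}, the class of the difference is zero, so the difference vanishes
in either case. This proves \eqref{cycles}, and with it Theorem \ref{t_main}.

\end{document}
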